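\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pr}{\mathbf P}
\newcommand{\ex}{\mathbf E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Ordered random walks with arbitrary increments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
{\bf Abstract.}
By the Sparre Andersen theorem, two independent copies of any non-degenerate random walk keep their order for $n$ steps with probability of order $n^{-1/2}$. We prove a counterpart of this theorem for $k$ copies. For every non-degenerate distribution of the increments, the probability is at least of order $n^{-k(k-1)/4}$ and at most of order $n^{-k+K}$, where $K$ is an absolute constant. The first exponent is optimal, and the second is optimal up to the value of $K$. For continuous increments and a common starting point, the constants do not depend on the distribution. Under a mild condition on the tail we also show that the probability equals an explicit product of truncated moments, up to a power of $n$ which does not depend on $k$.
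\\[3mm]
{\bf Key words:} Weyl chamber, exit time, Sparre Andersen theorem, heavy tails, infinite variance\\
{\bf AMS Subject Classification:} Primary 60G50; Secondary 60G40, 60E15
}

\section{Main results and discussion}
\subsection{Introduction}
Let $X_i(j)$ be independent copies of a random variable $X$. Put $S_i(n)=X_i(1)+\dots+X_i(n)$ and $S=(S_1,\dots,S_k)$. We study the exit time
$$
\tau_x=\min\{n\ge1:\ x+S(n)\notin W\}
$$
from the Weyl chamber $W=\{x\in\mathbb R^k: x_1<\dots<x_k\}$. The numbers $x_{i+1}-x_i$ are called the gaps of $x$.

For $k=2$ the distribution of $X$ plays no role. If $X$ has no atoms, then by the theorem of Sparre Andersen \cite{SA}
\begin{equation}\label{SA}
\pr(\tau_0>n)=\binom{2n}{n}4^{-n}\sim(\pi n)^{-1/2}.
\end{equation}
For $k\ge3$ the known results need moments or regular variation. Eichelsbacher and K\"onig \cite{EK} obtained the Brownian rate $n^{-k(k-1)/4}$ under high moment assumptions. Denisov and Wachtel \cite{DW10} showed that $\ex|X|^{k-1}<\infty$ suffices for $k\ge4$. For $k=3$ it suffices that $\ex X^2\log(1+|X|)<\infty$, see \cite{DFZ}.

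Our starting point is the paper \cite{DW12}. There Denisov and Wachtel found the rate $n^{-\alpha/2-(k-1)(k-2)/4}$ for power tails of index $\alpha\in(k-2,k-1)$, $k\ge4$. They also predicted the rates for smaller $\alpha$, among them $n^{-k+3/2}$ for $\alpha<2$. The infinite variance theory of \cite{CDPW} concerns rotationally invariant limits and circular cones, so it does not apply to independent walks. Xu and Schwarz \cite{XS} simulated ordered stable walks, observed that the exponent depends on $\alpha$, and asked for a multidimensional version of \eqref{SA}.

The aim of this paper is to estimate $\pr(\tau_x>n)$ with no assumption on $X$.

\subsection{Universal bounds for the tail of $\tau_x$}
Let $X'$ be an independent copy of $X$, and set
$$
q(r)=\ex\min\{1,(X-X')^2/r^2\},\quad r>0.
$$

\begin{theorem}\label{T1}
There exist absolute constants $C,K$, and constants $c_k>0$ depending on $k$ only, such that for every distribution of $X$ and all $k\ge2$, $n\ge1$, $x\in W$,
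\begin{equation}\label{main}
c_k\,n^{-k(k-1)/4}\le\pr(\tau_x>n)\le C^k\bigl(1+n\,q(x_k-x_1)\bigr)^{K-k}.
\end{equation}
If $X$ has no atoms, then also
\begin{equation}\label{main0}
c_k\,n^{-k(k-1)/4}\le\pr(\tau_0>n)\le C^kn^{K-k}.
\end{equation}
\end{theorem}

The lower bound says that no distribution makes it harder to keep the order than the Gaussian one, up to a constant. It is attained in the setting of \cite{DW10}.

The upper bound has the following meaning. Suppose that $\pr(|X|>r)$ is regularly varying of index $-\alpha$ with $0<\alpha<2$. Then a walk can get out of the way for $n$ steps by one initial jump, which has probability of order $1/n$. This is the strategy proposed in \cite{DW12}. Theorem \ref{T1} shows that, whatever the distribution, all other strategies together can save this price for only a bounded number of walks. For atomless $X$ with such a tail, Theorems \ref{T1} and \ref{T2} give
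\begin{equation}\label{stable}
c\,n^{-k+3/2}\le\pr(\tau_x>n)\le C'n^{-k+K},
\end{equation}
with $c,C'$ independent of $n$. Thus the exponent predicted in \cite{DW12} is correct up to an error bounded uniformly in $k$ and $\alpha$. It also follows that the upper exponent in Theorem \ref{T1} is optimal up to the value of $K$.

\subsection{Dependence on the distribution of the increments}
Assume that $X$ has no atoms. A shift of $X$ does not change $\tau_x$, so we may take zero to be a median of $X$. Define
$$
Q(r)=\ex\min\{1,X^2/r^2\},\qquad Q(0)=1.
$$
This function is continuous, tends to zero, and is strictly decreasing where it is less than one. For $t>1$ define $a(t)$ by $Q(a(t))=1/t$, and put
$$
\mu_j(t)=\ex\min\{1,|X|/a(t)\}^j .
$$

\begin{theorem}\label{T2}
There exist constants $C_k$ such that, for every atomless $X$ with median zero and all $n\ge2$,
\begin{equation}\label{T2up}
\pr(\tau_0>n)\le C_k\,n^{K+2}\prod_{j=2}^{k-1}\mu_j(n).
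\end{equation}
Assume in addition that, for some $\lambda>1$ and all large $r$,
\begin{equation}\label{PD}
\pr(|X|>\lambda r)\le\tfrac12\pr(|X|>r).
\end{equation}
Then, with $c>0$ depending on $k$ and on the distribution of $X$,
\begin{equation}\label{T2low}
\pr(\tau_0>n)\ge c\,n^{-1/2}\prod_{j=2}^{k-1}\mu_j(n).
\end{equation}
\end{theorem}

Condition \eqref{PD} holds for all regularly varying tails of negative index and for all rapidly varying tails. If the index is $-\alpha$ with $\alpha<2$, then Karamata's theorem gives $\mu_j(n)\asymp1/n$ for $j\ge2$, whence \eqref{stable}. If $\pr(|X|>r)\asymp r^{-\alpha}$ with a non-integer $\alpha>2$, then $\mu_j(n)\asymp n^{-\min(j,\alpha)/2}$. So the right hand side of \eqref{T2low} gives the rates proved or predicted in \cite{DW12} in one formula.

\subsection{Some remarks}
The value of $K$ given by our proof is very large, so the upper bounds are of interest for large $k$. For small $k$ one can condition on $S_{k-1}$ and use the Harris inequality, \eqref{SA} and induction. For atomless $X$ this gives $\pr(\tau_0>n)\le(\pi n)^{-(k-1)/2}$. We do not determine the exact exponent in \eqref{stable}. The simulations in \cite{XS} indicate that it is smaller than $k-3/2$.

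Ben-Naim, Krapivsky and Lemons \cite{BKL} studied the probability that the running maxima of $k$ independent i.i.d.\ sequences are ordered. They placed its exponent between $k-\sum_{j\le k}1/j$ and $k$. Their model is the limit of ours for $X=e^{U/\eta}$, with $U$ uniform and $\eta\to0$. Since \eqref{main0} is uniform in the distribution, their exponent is at least $k-K$.

For the upper bound we code every walk by a staircase on logarithmic scales. We then show that ordered staircases are almost determined by the positions of their corners. This step is modelled on Viennot's shadow lines \cite{V}.

For the lower bound we combine the big jump from \cite{DW12} with the Vandermonde martingale used in \cite{EK,DW10}. Recursive estimates near the boundary also go back to \cite{DW10}. The new observation is that a jump, taken from the last range of scales in which the truncated variance grows, compensates for all the loss caused by this growth. The use of $Q$ as a scale function is classical, see \cite{P}.

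\section{One-dimensional estimates}
It suffices to prove Theorem \ref{T1} for atomless $X$. Indeed, replace $X$ by $X+\eta U$, with $U$ independent and uniform on $[0,1]$. The upper bound passes to the limit $\eta\to0$ by Fatou's lemma. For the lower bound, let $n\eta$ be smaller than all gaps of $x$. If the perturbed walk started at $0$ stays in $W$ up to time $n$, then $\tau_x>n$.

From now on $X$ is atomless with median zero. Then $Q/2\le q\le4Q$ and $Q(\theta r)\le\theta^{-2}Q(r)$ for $\theta\le1$. The function
$$
\sigma^2(t):=a(t)^2/t=\ex\min\{X^2,a(t)^2\}
$$
is continuous and non-decreasing. Therefore
\begin{equation}\label{agrow}
a(s)\le\sqrt{s/t}\;a(t),\quad s\le t.
\end{equation}
Let $v(t)$ be the mean of the clipped variable $\max\{-a(t),\min\{X,a(t)\}\}$.

\begin{lemma}\label{L1}
{\rm(a)} For every bounded stopping time $\rho$ of $S$,
$$
\pr\Bigl(\max_{j\le\rho}|S_1(j)-jv(t)|\ge a(t)\Bigr)\le2\ex\rho/t.
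$$
{\rm(b)} $|v(t)|\le a(t)/\sqrt t$, and $|v(t)-v(s)|\le a(t)/\sqrt{st}$ for $s\le t$.\\
{\rm(c)} $\sup_z\pr(z\le S_1(u)\le z+a(t))\le C\sqrt{t/u}$.
\end{lemma}
\begin{proof}
One of the first $\rho$ steps is changed by clipping with probability at most $\ex\rho/t$. The clipped steps have variance at most $a(t)^2/t$, so Kolmogorov's inequality gives (a). The variables clipped at $a(s)$ and at $a(t)$ differ by at most $\min\{|X|,a(t)\}1\{|X|>a(s)\}$, so (b) follows from the Cauchy--Schwarz inequality. Part (c) follows from Esseen's inequality \cite{E}: for every distribution of $X$ and every $r>0$,
\begin{equation}\label{Ess}
\sup_z\pr(z\le S_1(u)\le z+r)\le C\,(u\,q(r))^{-1/2},
\end{equation}
where $C$ is an absolute constant.
\end{proof}

Part (a) implies that, for all $r>0$,
\begin{equation}\label{diff}
\pr\Bigl(\max_{j\le u}|S_2(j)-S_1(j)|\ge2r\Bigr)\le4uQ(r).
\end{equation}

A sequence of $u\le t$ steps with partial sums $\omega(j)$ is called \emph{$t$-confined} if $|\omega(j)-jv(t)|\le a(t)$ for all $j\le u$. By \eqref{agrow} and part (b), for $j\le s\le t$,
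\begin{equation}\label{conc}
|\omega(j)-jv(s)|\le Aa(s)\ \Longrightarrow\ |\omega(j)-jv(t)|\le(A+1)\sqrt{s/t}\;a(t).
\end{equation}
Hence a concatenation of a bounded number of such pieces, with $A$ and $s/n$ bounded, is $Bn$-confined for every large enough constant $B$. We shall use this without further comment.

\section{Proof of the upper bound in Theorem \ref{T1}}
All constants in this section are absolute. Let $R$ be a large perfect square, $M=R^4$ and $H=2M$. Let $t_0$ be a positive multiple of $M$, and put $t_\ell=t_0R^\ell$. For use in Section 5 we allow the walks to have different lifetimes.

\begin{proposition}\label{P1}
Let $|x_i|\le a(t_0)$, let $L_1,\dots,L_k\ge0$ be integers and let $L=\max L_i$. Let $\mathcal O$ be the event that $x_i+S_i(t)\le x_j+S_j(t)$ whenever $i<j$ and $t\le\min\{t_{L_i},t_{L_j}\}$. Then
$$
\pr(\mathcal O)\le C^kR^{KL-L_1-\dots-L_k}.
$$
\end{proposition}
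\begin{proof}
{\bf Coding of one walk.} Fix $i$ and put
$$
D_\ell(t)=\frac{x_i+S_i(t)-tv(t_\ell)}{a(t_\ell)}.
$$
Let $m>\ell$ and $t\le t_{\ell+1}$. Lemma \ref{L1}(b) gives
\begin{equation}\label{frames}
\Bigl|D_m(t)-\frac{a(t_\ell)}{a(t_m)}D_\ell(t)\Bigr|\le\sqrt R.
\end{equation}
Since $a(t_\ell)/a(t_m)\le R^{-1/2}$, it follows that
\begin{equation}\label{nest}
|D_\ell(t)|\le2H\ \Longrightarrow\ |D_m(t)|\le H/2.
\end{equation}

We define levels $\lambda(s)$ recursively. Let $\lambda(0)=\min\{m\ge0:|D_m(t_0)|\le H\}$. Suppose that $\lambda(s)=\ell$. If $\ell>s$ and $|D_\ell(t_{s+1})|\le2H$, put $\lambda(s+1)=\ell$. Otherwise we say that the walk has a \emph{corner} at $(s,\ell)$, and put
$$
\lambda(s+1)=\min\{m>\ell:\ |D_m(t_{s+1})|\le H\}.
$$
The minima exist because $D_m(t)\to0$ as $m\to\infty$. The sequence $\lambda$ is non-decreasing, $\lambda(s)\ge s$, and $|D_{\lambda(s)}(t_s)|\le2H$. Every value of $\lambda$ is the level of exactly one corner.

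We record only the corners with level below $L_i$. Denote them, in increasing order, by $(s_1,\ell_1),\dots,(s_r,\ell_r)$, and set $s_0=-1$, $\ell_{r+1}=L_i$. The \emph{signature} of a corner $(s,\ell)$ is the vector $(z_1,\dots,z_M)$, where $z_p$ is $\lfloor D_\ell(pt_{s+1}/M)\rfloor$ clipped to $[-2H-1,2H+1]$. The \emph{code} of the walk is the list of its recorded corners with their signatures.

\medskip
{\bf Probability of a code.} We claim that every code has probability at most
\begin{equation}\label{code}
2R\cdot R^{-L_i}\prod_{j=1}^r\frac{10}{R}\,R^{-(\ell_j-s_j)}.
\end{equation}
By Lemma \ref{L1}(a), $\pr(\lambda(0)\ge\ell_1)\le2R^{1-\ell_1}$. This event depends on the steps up to $t_0$. Call $[t_{s_{j-1}+1},t_{s_j+1}]$ the $j$-th stage. It suffices to show that the code forces an event which depends only on the steps in this stage and has probability at most $(10/R)R^{s_j-\ell_{j+1}}$. Then \eqref{code} follows by independence.

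Write $s,\ell,\ell'$ for $s_j,\ell_j,\ell_{j+1}$. At the start of the stage $|D_\ell|\le H$. Let $p_0$ be the first $p$ such that $pt_{s+1}/M$ belongs to the stage. There are two cases.

Suppose first that $|z_{p_0}|\ge H+2$, or that $|z_{p+1}-z_p|\ge2$ for some $p\ge p_0$. Then the code specifies a subinterval $I$ of the stage, of length at most $t_{s+1}/M$, over which $D_\ell$ changes by at least $1$. By Lemma \ref{L1}(a) this has probability at most $(2/M)R^{s+1-\ell}$, which is enough if $\ell'=\ell+1$. Note that this bound does not exceed $2R/M$.

If $\ell'\ge\ell+2$, put $m=\ell'-1$. Then $|D_m|>H$ at the end of the stage, while $|D_m|\le H/2$ at its start by \eqref{nest}. So $D_m$ changes by at least $1$ over $I$ or over one of the two remaining parts of the stage. The steps in these two parts are independent of those in $I$. Hence the probability is at most
$$
\frac2MR^{s+1-m}+2\cdot\frac{2R}{M}\cdot2R^{s+1-m}\le\frac{10R^3}{M}R^{s-\ell'}=\frac{10}RR^{s-\ell'}.
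$$

In the second case $|z_p|\le H+M$ for all $p\ge p_0$. These values are not affected by clipping, and $|D_\ell(t_{s+1})|\le2H$. Thus $s=\ell$, and $\ell'=\ell+1$ by \eqref{nest}. The times $t_\ell(1+u\sqrt R)$, $u=0,\dots,\sqrt R-1$, belong to the stage and appear in the signature. Each increment of $S_i$ between two consecutive such times lies in a prescribed interval of length $2a(t_\ell)$. By Lemma \ref{L1}(c), the probability of this is at most $(CR^{-1/4})^{\sqrt R-1}$, which is less than $10R^{-2}$ for large $R$. This proves \eqref{code}.

\medskip
{\bf Counting ordered codes.} Let $n_{s,\ell}$, $0\le s\le\ell<L$, be the number of walks with a recorded corner at $(s,\ell)$. We fix these numbers and count the $k$-tuples of codes which can occur on $\mathcal O$. Put
$$
\nu_\ell=\sum_sn_{s,\ell}+\#\{i:L_i=\ell\},\qquad\nu=\sum_\ell\nu_\ell=k+\sum_{s,\ell}n_{s,\ell}.
$$
For every walk let $e(\ell)=\min\{r\ge0:|D_\ell(t_r)|>2H\}$. We say that the exit from level $\ell$ is downwards or upwards according to the sign of $D_\ell(t_{e(\ell)})$. For $s\le\ell$ we have
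\begin{equation}\label{sandwich}
\lambda(s)\le\ell\ \Longrightarrow\ e(\ell)>s\ \Longrightarrow\ \lambda(s)\le\ell+1.
\end{equation}
The first implication follows from \eqref{nest}. For the second, suppose that $r\le s$ is the first index with $\lambda(r)>\ell+1$. By \eqref{nest}, $|D_{\ell+1}(t_r)|\le H$. If $r=0$ or $\lambda(r-1)\le\ell$, this contradicts the minimality in the definition of $\lambda(r)$. If $\lambda(r-1)=\ell+1$, then there is no corner at $(r-1,\ell+1)$, which is again a contradiction.

Let $A_\ell=\{i:L_i>\ell\}$, and let $I_{s,\ell}$ be the set of walks in $A_\ell$ with $e(\ell)>s$. By \eqref{sandwich}, this set contains all walks with a recorded corner at $(s,\ell)$. Every walk $i$ in it satisfies $s\le\lambda(s)\le\ell+1\le L_i$. So either it has a recorded corner of level $\lambda(s)$, or $L_i=\lambda(s)$. Therefore
$$
|I_{s,\ell}|\le F_{s,\ell}:=\nu_s+\dots+\nu_{\ell+1}.
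$$

On $\mathcal O$ the walks in $A_\ell$ are ordered up to time $t_{\ell+1}$. Hence those with $e(\ell)\le s$ and a downward exit form an initial segment of $A_\ell$. Those with $e(\ell)\le s$ and an upward exit form a final segment, and $I_{s,\ell}$ is the segment in between. Let $d_\ell$ be the number of walks in $A_\ell$ with $e(\ell)\le\ell$ and a downward exit. It follows that every element of $I_{s,\ell}$ has its rank in $A_\ell$ in the interval
\begin{equation}\label{ranks}
(d_\ell-F_{s,\ell},\,d_\ell+F_{s,\ell}].
\end{equation}

Next we show that
\begin{equation}\label{centre}
|d_{\ell+1}-d_\ell|\le\nu_\ell+\nu_{\ell+1}+\nu_{\ell+2}.
\end{equation}
Take $i\in A_\ell$ which is not counted on the right. Then $L_i\ge\ell+3$, and $\lambda$ omits the values $\ell,\ell+1,\ell+2$. Let $r\le\ell$ be the first index with $\lambda(r)\ge\ell$. By \eqref{sandwich}, $e(\ell)=e(\ell+1)=r$. By \eqref{frames}, the two exits have the same direction. So $i$ contributes equally to $d_\ell$ and $d_{\ell+1}$, and \eqref{centre} follows.

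Since $d_L=0$ and $1+2y\le e^{2y}$, there are at most $e^{6\nu}$ possible sequences $(d_\ell)$. Fix one of them, and write $h=\ell-s$. By \eqref{ranks}, the set of walks with a recorded corner at $(s,\ell)$ can be chosen in at most
$$
\binom{2F_{s,\ell}}{n_{s,\ell}}\le2^{hn_{s,\ell}}(1+2^{-h})^{2F_{s,\ell}}\le2^{hn_{s,\ell}}\exp\{2^{1-h}F_{s,\ell}\}
$$
ways. Moreover,
$$
\sum_{s,\ell}2^{1-h}F_{s,\ell}\le\nu\sum_{h\ge0}2^{1-h}(h+2)=12\nu.
$$
Finally, among the walks with a given corner, every coordinate of the signature is a non-decreasing function of $i$. So their signatures can be chosen in at most $(n_{s,\ell}+1)^\Gamma$ ways, where $\Gamma=M(4H+3)$.

\medskip
{\bf Summation.} We multiply these counts by the bounds \eqref{code} and sum over all arrays $(n_{s,\ell})$. This gives
$$
\pr(\mathcal O)\le(2Re^{18})^kR^{-\sum L_i}\prod_{0\le s\le\ell<L}\ \sum_{u\ge0}(u+1)^\Gamma\Bigl(\frac{10e^{18}}{R}\Bigl(\frac2R\Bigr)^{\ell-s}\Bigr)^u.
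$$
Fix $R\ge20e^{18}$ large enough for the preceding steps. The inner sum is then at most $1+C(2/R)^{\ell-s}$. Hence the product is at most $e^{2CL}=R^{KL}$, with an absolute constant $K$.
\end{proof}

We now deduce the upper bounds in Theorem \ref{T1}. They are trivial if $k\le K$, so let $k>K$. We may assume that $x_1=0$. Take $t_0=M\lceil1/Q(x_k)\rceil$. Then $a(t_0)\ge x_k$ and $nq(x_k)\le8Mn/t_0$, where we put $q(0)=1$. If $n<t_0$, the bounds hold for a large enough $C$. Otherwise apply Proposition \ref{P1} with all $L_i$ equal to the largest $L$ such that $t_L\le n$, and note that $R^L>n/(Rt_0)$.

\section{Proof of the lower bound in Theorem \ref{T1}}
In this section constants may depend on $k$ and on the parameters named in the statements, but not on the distribution of $X$. We write $N=N_k=k(k-1)/2$. We shall often use the fact that enlarging the initial gaps enlarges the gaps at all times.

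We first show that the walks can be separated, within one time scale, with probability bounded from below.

\begin{lemma}\label{L2}
For every $\Lambda\ge1$ there exist $u_0,c,B>0$ with the following property. Let $u\ge u_0$ and let the initial gaps be at least $a(u/\Lambda)$. Then, with probability at least $c$, the walks remain ordered for $u$ steps, are $Bu$-confined, and end with gaps at least $a(\Lambda u)$.
\end{lemma}
\begin{proof}
By Lemma \ref{L1}(a), the confinement can be added at the end by choosing $B$ large. Put $l=\lfloor u/k\rfloor$, $d=a(u/\Lambda)/(5k)$ and $Z=S_2-S_1$.

Split the time into blocks of length $\lfloor u/(3200k^2\Lambda)\rfloor$. By \eqref{diff} and symmetry, with probability at least $1/4$ the walk $Z$ moves by less than $d/2$ during a block and its total increment has a prescribed sign. Choosing in each block the sign which leads towards zero, we get $\pr(\max_{j\le l}|Z(j)|\le d)\ge c_0$. By Fubini's theorem there is a deterministic path $f$, $f(0)=0$, such that $Z^f=S_1-f$ satisfies
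\begin{equation}\label{tube}
\pr\Bigl(\max_{j\le l}|Z^f(j)|\le d\Bigr)\ge c_0.
\end{equation}

Let $A\ge\Lambda$ and $r=a(Au)$. We claim that, for $u\ge u_0(A)$,
\begin{equation}\label{far}
\pr(|Z^f(l)|\ge r)\ge c(A)>0.
\end{equation}
Let $w=\lfloor l/p\rfloor$, where $p\ge8$ is an integer, and let $\varphi(s)=|\ex e^{isX/r}|^2$. For $s\in[0,1]$ we have $w(1-\varphi(s))\le2wq(r)\le1$, so that $1-\varphi^w\ge w(1-\varphi)/2$. Since $\int_0^1(1-\cos sy)\,ds\asymp\min\{1,y^2\}$, we obtain
$$
\ex\min\{1,Z(w)^2/r^2\}\ge cwq(r)\ge2\theta,\qquad\theta:=c'/(Ap).
$$
Thus $\pr(Z(w)\ge r\sqrt\theta)\ge\theta/2$. Choose $p$ so large that $p\sqrt\theta\ge2$. Then $\pr(Z(l)\ge2r)\ge\frac12(\theta/2)^p$, which implies \eqref{far}.

The Harris inequality states that increasing events in independent variables are positively correlated. Applying it to \eqref{tube} and \eqref{far}, we find that the event $\{\min_{j\le l}Z^f(j)\ge-d,\ Z^f(l)\ge r\}$, or its mirror image, has probability at least $c_0c(A)/2$. Furthermore, for $A'\ge A$, \eqref{tube} and \eqref{diff} yield
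$$
c_0\,\pr\Bigl(\max_{j\le l}|Z^f(j)|>a(A'u)/3\Bigr)\le\pr\Bigl(\max_{j\le l}|Z(j)|>a(A'u)/5\Bigr)\le C/A'.
$$
So there is $A'=A'(A)$ such that the event
$$
\bigl\{-d\le Z^f(j)\le a(A'u)/3\text{ for }j\le l,\quad Z^f(l)\ge a(Au)\bigr\},
$$
or its mirror image, has probability bounded from below. We call these two events the upward and the downward move of size $a(Au)$.

Put $A_1=4\Lambda$ and $A_{i+1}=A'(A_i)$. At least $k-1$ of the numbers $A_1,\dots,A_{2k}$ give the same direction. By symmetry we may assume that it is upwards. Denote the corresponding sizes by $r_2<\dots<r_k$. For $i<k$, the move of size $r_i$ never exceeds $r_{i+1}/3$.

Split $[0,u]$ into at most $2k$ blocks of length $l$, the last one possibly shorter. For $i=k,\dots,2$, let the $i$-th walk make the move of size $r_i$ in block number $k+1-i$. In all its other blocks, let the increments of every walk follow $f$ as in \eqref{tube}. This has probability bounded from below. Apart from the upward displacements during the moves, every gap changes by at most $4kd<a(u/\Lambda)$. The $i$-th walk moves only after the $(i+1)$-th has risen by at least $r_{i+1}$. Hence the order is preserved, and the final gaps are at least $2r_2/3\ge a(\Lambda u)$.
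\end{proof}

The next lemma treats a range of scales in which $\sigma^2$ is almost constant.

\begin{lemma}\label{L3}
The following holds for all $\eps\le\eps_k$, where $\eps_k\in(0,1/8)$ depends on $k$ only. Let $1<m\le n$ satisfy
\begin{equation}\label{window}
\sigma^2(m)\ge(1-\eps)\sigma^2(n),
\end{equation}
and put $\sigma=\sigma(n)$. Let $T\ge m/\eps$ be an integer, $T_j=2^jT$ and $T_J\le n$. Call a step made during $(T_j,T_{j+1}]$ large if its modulus exceeds $a(T_j)$. Start the walks at time $T$ from $y\in W$. Let $E$ be the event that, up to time $T_J$, they remain ordered and make no large steps.

{\rm(a)} If $y_k-y_1\le h\sigma\sqrt T$ with $h\ge1$, then $\pr(E)\le Ch^N2^{J}2^{-JN/2}$.

{\rm(b)} Let the gaps of $y$ be at least $\sigma\sqrt T$. Then, with probability at least $c2^{-JN/2}$, the event $E$ occurs, the gaps at time $T_J$ are at least $c\sigma\sqrt{T_J}$, and the walks are $Cn$-confined.
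\end{lemma}
\begin{proof}
{\bf Truncation.} Put $V=\min\{|X|,a(n)\}/\sigma$, so that $\ex V^2=1$, and put $b=a(m)/\sigma\le\sqrt{\eps T}$. If $|X|>a(T_j)$, then $V^2\ge T_j/2$. Hence $\sum_{j<J}T_j\pr(|X|>a(T_j))\le4$, and with probability at least $e^{-8k}$ there are no large steps. It therefore suffices to prove both claims conditionally on this event.

Let $X^{(j)}$ be $X$ conditioned on $|X|\le a(T_j)$, and put $\xi_j=(X^{(j)}-\ex X^{(j)})/\sigma$. Then $\ex\xi_j^2\le2$ and $|\xi_j|\le2\sqrt{T_j}$. For an independent copy $\xi_j'$,
$$
\ex\min\{b^2,(\xi_j-\xi_j')^2\}\ge b^2\Bigl(\frac1{2m}-\frac2T\Bigr)\ge\frac18.
$$
In particular $b^2\ge1/8$. By \eqref{Ess}, a sum of $w\ge0$ independent copies of $\xi_j$ falls into a given interval of length $z$ with probability at most
\begin{equation}\label{anti}
C(z+b)/\sqrt{w+1}.
\end{equation}
Put $\beta_j=T_j^{-1/4}(\ex|\xi_j|^{5/2}+b^{1/2})$. We have $\ex|\xi_j|^{5/2}\le C\ex[V^{5/2};V^2\le T_j]$, and \eqref{window} gives $\ex[V^2;V>2b]\le4\eps/3$. Consequently,
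\begin{equation}\label{beta}
\sum_{j<J}\beta_j\le C\ex\bigl[V^2\min\{1,(V^2/T)^{1/4}\}\bigr]+C\eps^{1/4}\le C\eps^{1/4}.
\end{equation}

After centring and scaling we obtain a $k$-dimensional walk $Y$ with $Y_i(T)=(y_i-y_1)/\sigma$. During $(T_j,T_{j+1}]$ its steps $\xi(t)$ have independent coordinates distributed as $\xi_j$. In part (b) we may assume that all initial gaps equal $\sigma\sqrt T$, and we take $h=k$.

Let $\tau$ be the exit time of $Y$ from $W$, let $|\cdot|$ be the maximum norm, and let $\Delta(z)=\prod_{i<j}(z_j-z_i)$. The sequence $\Delta(Y(t))$ is a martingale. Indeed, $\ex\Delta(z+\xi(t))-\Delta(z)$ is an antisymmetric polynomial of degree less than $N$, and hence vanishes. Set
$$
p_j=\pr(\tau>T_j),\quad u_j=\ex[\Delta(Y(T_j));\tau>T_j],\quad U_j=\max\{(h\sqrt T)^N,u_0,\dots,u_j\}.
$$

\medskip
{\bf A priori bounds.} We distinguish whether or not all gaps of $Y(T_j)$ exceed $\eta\sqrt{T_j}$. By \eqref{anti},
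$$
p_j\le(\eta\sqrt{T_j})^{-N}u_j+C(\eta+\sqrt\eps)p_{j-1}.
$$
Choose $\eta$ and $\eps_k$ so small that $C(\eta+\sqrt\eps)2^{N/2}\le1/2$. Induction gives
\begin{equation}\label{pj}
p_j\le CU_jT_j^{-N/2}.
\end{equation}
Let $O_j=\max_{T_j\le t\le T_{j+1}}|Y(t)-Y(T_j)|$ and $Y_j^*=\max_{t\le T_j}|Y(t)|$. The inequalities of Doob and Rosenthal give $\|O_j\|_{2N}\le C\sqrt{T_j}$. Let $j_0$ be the first $j\ge0$ with $k2^{j/2}\ge h$. For $j\ge j_0$, Minkowski's inequality and \eqref{pj} yield
$$
\|Y_j^*1\{\tau>T_j\}\|_{2N}\le k\sqrt{T_j}\,p_j^{1/(2N)}+C\sum_{i<j}\sqrt{T_i}\,p_i^{1/(2N)}\le CU_j^{1/(2N)}T_j^{1/4}.
$$
Therefore
\begin{equation}\label{mom}
\ex\bigl[(1+Y_j^*/\sqrt{T_j})^{2N};\tau>T_j\bigr]\le CU_jT_j^{-N/2},\quad j\ge j_0.
\end{equation}
By optional stopping,
\begin{equation}\label{stop}
u_{j+1}-u_j=-\ex[\Delta(Y(\tau));T_j<\tau\le T_{j+1}].
\end{equation}

\medskip
{\bf Proof of (a).} One of the factors of $\Delta(Y(\tau))$ has modulus at most $2|\xi(\tau)|$, and the others at most $2(Y_j^*+O_j)$. The maximum of $|\xi(t)|$ over $(T_j,T_{j+1}]$ has $L^2$-norm at most
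$$
(kT_j\ex|\xi_j|^{5/2})^{2/5}\le C\beta_j^{2/5}\sqrt{T_j}.
$$
Apply the Cauchy--Schwarz inequality to \eqref{stop}, conditionally on the past at time $T_j$, and then use \eqref{mom} and \eqref{beta}. For $j\ge j_0$ and small $\eps$ we get $u_{j+1}-u_j\le C\beta_j^{2/5}U_j\le U_j$. For $j\le j_0$ we have $u_j\le\ex(2|Y(T_j)|)^N\le C(h\sqrt T)^N$. Thus $U_J\le C2^J(h\sqrt T)^N$, and (a) follows from \eqref{pj}.

\medskip
{\bf Proof of (b).} Here $j_0=0$. If $\Delta(Y(\tau))>0$, then at least two pairs of coordinates are inverted at time $\tau$. (For $k=2$ this cannot happen, and \eqref{loss} below is trivial.) The distance within an inverted pair is at most $2|\xi(\tau)|$, both at time $\tau-1$ and at time $\tau$. So, on $\{\tau=t\}$,
$$
\Delta(Y(t))\le C|\xi(t)|^2|Y(t)|^{N-2}\,1\Bigl\{\min_{i\ne i'}|Y_i(t-1)-Y_{i'}(t-1)|\le2|\xi(t)|\Bigr\}.
$$
Let $t=T_j+w$ with $1\le w\le T_j$. Condition on $\xi(t)$ and on the past at time $T_j$. By the Cauchy--Schwarz inequality and \eqref{anti}, the conditional mean of the right hand side is at most
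$$
C|\xi(t)|^2(|\xi(t)|+b)^{1/2}\,w^{-1/4}\,(Y_j^*+\sqrt{T_j})^{N-2}.
$$
We integrate over $\{\tau>T_j\}$, sum over $w$, and use \eqref{mom} and \eqref{stop}. The result is
\begin{equation}\label{loss}
u_j-u_{j+1}\le C\beta_jU_j.
\end{equation}
Since $u_0\ge T^{N/2}$, we have $\max_{j\le J}u_j\ge k^{-N}U_J$. Hence \eqref{beta} and \eqref{loss} give $u_J\ge k^{-N}U_J/2$ for small $\eps$.

By \eqref{mom}, the paths with $Y_J^*>B\sqrt{T_J}$ contribute at most $CB^{-N}U_J$ to $u_J$. By \eqref{pj}, the remaining paths which end with a gap below $\eta'\sqrt{T_J}$ contribute at most $C\eta'B^{N-1}U_J$. Choose $B$ large and then $\eta'$ small. The other paths then contribute at least $u_J/2$, and on them $\Delta\le(2B\sqrt{T_J})^N$. So their probability is at least $cU_JT_J^{-N/2}\ge c2^{-JN/2}$.

It remains to check the confinement. We have $|\ex X^{(j)}-v(T_j)|\le2a(T_j)/T_j$. Together with Lemma \ref{L1}(b) and \eqref{agrow}, this gives $\sum_{j<J}T_j|\ex X^{(j)}-v(n)|\le Ca(n)$. Since $\sigma Y_J^*\le Ba(n)$, the claim follows from \eqref{conc}.
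\end{proof}

For the rest of this section $\eps=\eps_k$.

\begin{lemma}\label{L4}
For every $\Lambda\ge1$ there exist $t_*,c,B>0$ with the following property. Let $t\ge t_*$, $n\ge2t$ and $\sigma^2(\Lambda t)\ge(1-\eps)\sigma^2(n)$. Start the walks at time $t$ with gaps at least $a(t)$. Then, with probability at least $c(t/n)^{N/2}$, they remain ordered up to time $n$, are $Bn$-confined, and end with gaps at least $a(n)$.
\end{lemma}
\begin{proof}
Let $T=\lceil\Lambda t/\eps\rceil$. If $n\le4T$, the claim follows from Lemma \ref{L2}. Otherwise use Lemma \ref{L2} to reach time $T$ with gaps at least $a(2T)\ge\sigma(n)\sqrt T$. Next apply Lemma \ref{L3}(b) with $m=\Lambda t$ and $T_J\in(n/4,n/2]$. The gaps at time $T_J$ are at least $ca(n)\ge a(c^2n)$. One more application of Lemma \ref{L2} brings us to time $n$.
\end{proof}

Let $g_k(n,B)$ be the probability that $\tau_0>n$, all gaps of $S(n)$ are at least $a(n)$, and the first $n$ steps of each of the $k$ walks are $Bn$-confined.

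\begin{lemma}\label{L5}
{\rm(a)} For every integer $t\ge8k^2$ we have $g_k(t,B)\ge c$, where $B$ and $c>0$ depend on $k$ and $t$ only.\\
{\rm(b)} There exist absolute constants $n_2,B,c>0$ such that $g_2(n,B)\ge cn^{-1/2}$ for $n\ge n_2$.
\end{lemma}
\begin{proof}
(a) Let $r=a(t)/\sqrt{2t}$. From $Q(a(t))=1/t$ we get $\pr(|X|\ge r)\ge1/(2t)$. By symmetry assume that $\pr(X\ge r)\ge1/(4t)$. For each $i<k$, a step of $S$ with
$$
X_1<\dots<X_i\le0,\qquad r\le X_{i+1}<\dots<X_k
$$
has probability at least $(4t)^{-k}/k!$. It increases all gaps, and the $i$-th one by at least $r$. Since $k\lceil\sqrt{2t}\rceil\le t$, we can make $t$ such steps using every $i$ at least $\sqrt{2t}$ times. The confinement is added by choosing $B$ large.

(b) Let $u=\lfloor n/2\rfloor$. By \eqref{SA} and Lemma \ref{L1}(c),
$$
\pr\bigl(\tau_0>u,\ S_2(u)-S_1(u)\le a(u/\Lambda)\bigr)\le C\Lambda^{-1/2}\pr(\tau_0>u/2)\le C(\Lambda u)^{-1/2}.
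$$
Now apply Lemma \ref{L1}(a) with $\rho=\min\{\tau_0,u\}$, for which $\ex\rho\le C\sqrt u$. The probability that $\tau_0>u$ and one of the walks is not $Bu$-confined is at most $CB^{-1}u^{-1/2}$. For large $\Lambda$ and $B$ these two bounds add up to less than $\pr(\tau_0>u)/2$. It remains to apply Lemma \ref{L2} between the times $u$ and $n$.
\end{proof}

We now add one walk by means of a big jump.

\begin{lemma}\label{L6}
Let $k\ge3$ and $A,B\ge4$. There exist $m_*,B',c>0$ with the following property. Let $m_*\le m\le n$ satisfy \eqref{window}. Put $s_j=2^jm$ and choose $J$ with $s_J\le n<s_{J+1}$. Let
$$
\pi_j=\pr\bigl(a(s_j)<|X|\le a(s_{j+1})\bigr),\ j<J,\qquad\pi_J=\pr\bigl(a(s_J)<|X|\le a(An)\bigr).
$$
Then
\begin{equation}\label{rec}
g_k(n,B')\ge c\sum_{j=0}^J\pi_j\;g_{k-1}\Bigl(\Bigl\lfloor\frac{s_j}{16B}\Bigr\rfloor,B\Bigr)\Bigl(\frac{s_j}n\Bigr)^{N_k/2}.
\end{equation}
\end{lemma}
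\begin{proof}
Fix $j$ and put $t=\lfloor s_j/(16B)\rfloor$, so that $a(s_j)\ge4a(Bt)$. We impose three independent events:
\begin{itemize}
\item $X_k(1)$ is positive and lies in the interval defining $\pi_j$;
\item the next $t-1$ steps of $S_k$ are $Bt$-confined, which has probability at least $1/2$;
\item the first $k-1$ walks realise the event defining $g_{k-1}(t,B)$.
\end{itemize}
Since $|v(Bt)|\le a(Bt)$, at the times $1,\dots,t$ we then have
$$
S_k-S_{k-1}\ge a(s_j)-3a(Bt)\ge a(t).
$$
From time $t$ on we apply Lemma \ref{L4} with $\Lambda=32B$. The resulting events are disjoint for different $j$, and on them all walks are $B'n$-confined. Negative jumps are treated in the same way, with $S_1$ in place of $S_k$. The average of the two bounds is \eqref{rec}.
\end{proof}

Given $m_0$ and $n>m_0$, let $m$ be the smallest number in $[m_0,n]$ satisfying \eqref{window}. Then $m<n$. Put $\bar X=\min\{|X|,a(n)\}$. If $m>m_0$, then \eqref{window} is an equality, and therefore
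\begin{equation}\label{mass}
\ex[\bar X^2;\bar X>a(m)]\ge\sigma^2(n)-\sigma^2(m)=\eps\,\ex\bar X^2.
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem \ref{T1}]
We show by induction on $k$ that there are $n_k,B_k,c>0$ such that
\begin{equation}\label{ind}
g_k(n,B_k)\ge cn^{-N_k/2},\quad n\ge n_k.
\end{equation}
This suffices, since $\pr(\tau_0>n)\ge(k!)^{-n}$ for all $n$. The case $k=2$ is Lemma \ref{L5}(b).

Let $k\ge3$, $A=2/\eps$ and $B=B_{k-1}$, where we may assume that $B\ge4$. Fix a large integer $m_0$, and let $n\ge2m_0$. If $m=m_0$, then \eqref{ind} follows from Lemma \ref{L5}(a) with $t=m_0$ and Lemma \ref{L4} with $\Lambda=1$.

Let $m>m_0$. On the event defining $\pi_j$ we have $\bar X^2\le2s_j\sigma^2(n)$. Moreover, $\ex[\bar X^2;|X|>a(An)]\le\sigma^2(n)/A$. So \eqref{mass} gives $\sum_j\pi_js_j\ge\eps/4$. Since $N_k-N_{k-1}=k-1\ge2$, Lemma \ref{L6} and the induction hypothesis yield
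$$
g_k(n,B')\ge cn^{-N_k/2}\sum_j\pi_js_j^{(k-1)/2}\ge c'n^{-N_k/2}.
$$
This proves \eqref{ind} for a large enough $B_k$.
\end{proof}

\section{Proof of Theorem \ref{T2}}
{\bf Lower bound.} In this part constants may depend on the distribution of $X$. We prove by induction that, for some $B_k$ and all large $n$,
\begin{equation}\label{ind2}
g_k(n,B_k)\ge cn^{-1/2}\prod_{i=2}^{k-1}\mu_i(n).
\end{equation}
For $k=2$ this is Lemma \ref{L5}(b). For $k\ge3$ take $\eps=\eps_k$, $A=\max\{4,\lambda^2\}$ and $B=B_{k-1}\ge4$. Fix a large integer $m_0$, and define $m$ and $\bar X$ as in \eqref{mass}. The probability measures
$$
\kappa_i(dy)=y^i\,\pr(\bar X\in dy)/\ex\bar X^i
$$
have monotone likelihood ratios, so they increase stochastically with $i$. Let $F$ be the distribution function of $\kappa_{k-1}$.

Suppose that $F(a(m))>1-\eps$. Then $\kappa_i[0,a(m)]>1-\eps$ for $2\le i\le k-1$, and $m=m_0$ by \eqref{mass}. Hence $\ex\bar X^i\le2a(m_0)^i$ and $\mu_i(n)\le2(m_0/n)^{i/2}$. In this case \eqref{ind2} follows from \eqref{ind}.

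Suppose now that $F(a(m))\le1-\eps$. For $s\le n$ and $i\le k-1$, \eqref{agrow} gives
$$
\mu_i(s)\ge\frac{\ex[\bar X^i;\bar X\le a(s)]}{a(s)^i}\ge F(a(s))\,\mu_i(n)\,(n/s)^{i/2}.
$$
Insert the induction hypothesis into \eqref{rec}. Since $\mu_i$ is non-increasing, we may use the last bound with $s=\min\{s_{j+1},n\}$ in the $j$-th summand. On the event defining $\pi_j$ we have $\bar X\le a(s)\le\sqrt{2s_j/n}\,a(n)$. As a result,
$$
g_k(n,B')\ge cn^{-1/2}\prod_{i=2}^{k-2}\mu_i(n)\;\ex\Bigl[\Bigl(\frac{\bar X}{a(n)}\Bigr)^{k-1}F(\bar X)^{k-3};\ a(m)<|X|\le a(An)\Bigr].
$$
The integrand equals one on $\{|X|>a(n)\}$, and $a(An)\ge\lambda a(n)$. So, by \eqref{PD}, the restriction $|X|\le a(An)$ costs at most a factor $2$. The expectation is therefore at least
$$
\frac{\mu_{k-1}(n)}2\int_{(a(m),\infty)}F^{k-3}d\kappa_{k-1}\ge\frac{\mu_{k-1}(n)}2\int_0^\eps z^{k-3}dz.
$$
This proves \eqref{ind2}, and hence \eqref{T2low}.

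\medskip
{\bf Upper bound.} Now constants depend on $k$ only. Let $\eps=\min_{2\le r\le k}\eps_r$, define $m$ with $m_0=2$, and put $T=\lceil m/\eps\rceil$. We first note that
\begin{equation}\label{mulow}
\mu_i(n)\ge n^{-i/2}\quad\text{and}\quad\mu_i(n)\ge cT^{-1}(T/n)^{i/2},\qquad2\le i<k.
\end{equation}
The first bound is Jensen's inequality, and it implies the second if $m=2$. If $m>2$, the second bound follows from \eqref{window} and \eqref{mass}. If $n<2T$, then $\mu_i(n)\ge c/n$, and \eqref{T2up} follows from Theorem \ref{T1}. So let $T_j=2^jT$ and $T_J\le n<T_{J+1}$ with $J\ge1$.

We consider only the steps up to time $T_J$. Large steps after time $T$ are defined as in Lemma \ref{L3}. A step made up to time $T$ is called large if its modulus exceeds $a(T)$. To the $i$-th walk we attach two numbers.
\begin{itemize}
\item Let $j_i$ be the smallest $j<J$ such that all large steps of this walk have modulus at most $a(T_j)$. If there is no such $j$, put $j_i=J$. The walk has no large steps after time $T_{j_i}$.
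\item If $j_i=0$, put $w_i=T$. If $j_i\ge1$, the walk has a step of modulus greater than $a(T_{j_i-1})$ at some time $s\le T_{j_i}$. For the first such $s$, let $w_i$ be the largest element of $\{0,1,2,4,\dots\}$ smaller than $s$.
\end{itemize}
The array $(j_i,w_i)_{i\le k}$ takes at most $(C\log n)^{2k}$ values.

If $j_i\le j<J$, then all steps of $S_i$ up to time $T_j$ have modulus at most $a(T_j)$. Put $h=4k^2\log n$ and apply Bernstein's inequality to the clipped steps. Outside an event of probability at most $2kJe^{-h/4}=2kJn^{-k^2}$, we have
\begin{equation}\label{spread}
|S_i(T_j)-T_jv(T_j)|\le h\,a(T_j)\quad\text{whenever }j_i\le j<J.
\end{equation}
By \eqref{mulow} the exceptional event can be neglected.

Fix a value of the array. Let $j_{(1)}\le\dots\le j_{(k)}$ be the numbers $j_i$ in increasing order, and put $j_{(k+1)}=J$. If $\tau_0>n$, \eqref{spread} holds, and the array takes the fixed value, then the following three events occur.

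First, any two walks $i,i'$ are ordered up to time $\min\{w_i,w_{i'}\}$. Apply Proposition \ref{P1}, with $t_0=M$, to the walks with $w_i\ge M$. The probability of this event is at most $Cn^K\prod_i(1+w_i)^{-1}$.

Second, every walk with $j_i\ge1$ has a step of modulus greater than $a(T_{j_i-1})$ during $(w_i,\min\{2w_i+1,T_{j_i}\}]$. This event is independent of the first one, and its probability is at most
$$
\prod_{i:\,j_i\ge1}(1+w_i)\,\pr(|X|>a(T_{j_i-1})).
$$

Third, for every $r=2,\dots,k$, the $r$ walks with the smallest $j_i$ remain ordered and make no large steps between the times $T_{j_{(r)}}$ and $T_{j_{(r+1)}}$. If this period is non-empty, then by \eqref{spread} they start it within distance $2h\sigma(n)\sqrt{T_{j_{(r)}}}$ of each other. The first two events involve only steps of the $i$-th walk up to time $T_{j_i}$. So we can apply Lemma \ref{L3}(a) to these periods one after another. The conditional probability of the third event is at most
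$$
Ch^{k^3}2^J\prod_{r=2}^k\Bigl(\frac{T_{j_{(r)}}}{T_{j_{(r+1)}}}\Bigr)^{N_r/2}\le Ch^{k^3}n\prod_{r=2}^k\Bigl(\frac{T_{j_{(r)}}}{n}\Bigr)^{(r-1)/2}.
$$

Put $\gamma_0=1/T$ and $\gamma_j=\pr(|X|>a(T_{j-1}))$ for $j\ge1$. The product of the three bounds is at most
$$
Ch^{k^3}n^{K+1}\prod_{r=3}^k\gamma_{j_{(r)}}\Bigl(\frac{T_{j_{(r)}}}{n}\Bigr)^{(r-1)/2}.
$$
Here $\gamma_j(T_j/n)^{(r-1)/2}\le C\mu_{r-1}(n)$ for all $j\le J$. For $j=0$ this is \eqref{mulow}. For $j\ge1$ it is Markov's inequality, since $a(T_{j-1})\ge\frac12\sqrt{T_j/n}\,a(n)$ by \eqref{window}. Summing over the values of the array, we obtain
$$
\pr(\tau_0>n)\le C(\log n)^{k^3+2k}\,n^{K+1}\prod_{i=2}^{k-1}\mu_i(n),
$$
which implies \eqref{T2up}.\qed

\end{document}
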